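\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\De}{\Delta}
\newcommand{\tDn}{\widetilde{\Delta}_n}
\newcommand{\ov}{\overline}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\DD}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Mertens function and the Lindel\"of Hypothesis]
{The Mertens function and the Lindel\"of Hypothesis}
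\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to sign, the Mertens function $M(n)$ is the Euler characteristic of Bj\"orner's complex of squarefree integers. The best published bound for it is $O(n^{\theta})$ with $\theta=0.8748\ldots$

We show that the Lindel\"of Hypothesis for the Hecke $L$-functions of $\Q(i)$ implies
$$M(n)=O(n^{\theta})\quad\text{for all }\theta>\frac56 .$$
Equivalently, it implies that $\zeta(s)$ has no zeros with $\Re s>5/6$.

The main new ingredient is a mean value theorem for quartic characters, proved under the same hypothesis. Over a family of size $U$ it gives square-root cancellation for products of short prime sums of total length up to $U^{3/4}$. For general coefficients such a bound is known to fail beyond $U^{1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Write $M(n)=\sum_{k\le n}\mu(k)$. Bj\"orner \cite{Bj} observed that $-M(n)$ is the reduced Euler characteristic of the simplicial complex $\De_n$ formed by the squarefree integers up to $n$, and he found the asymptotics of its Betti numbers. The question behind his paper is how fast $M(n)$ grows. For $1/2\le\Theta<1$ one has
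$$
M(n)=O(n^{\theta})\text{ for all }\theta>\Theta
\quad\Longleftrightarrow\quad
\zeta(s)\ne0\text{ for }\Re s>\Theta,
$$
by Littlewood's argument \cite[\S14.25]{Ti}. The first admissible values below $1$, namely $7/8$ and $11/12$, appeared in 2026 in manuscripts of OpenAI \cite{OA1,OA2}. Liu \cite{Li} and Xu and Sang \cite{XS} have refined $7/8$ to $0.87495\ldots$ and $0.8748867$.

Here we ask what follows if $L$-functions are assumed to be \emph{small} on the critical line, without assuming any zero-free region. By a theorem of Hal\'asz and Tur\'an \cite{HT}, the Lindel\"of Hypothesis implies that $\zeta(s)$ has only $O(T^{\eps})$ zeros up to height $T$ to the right of any line $\Re s=3/4+\de$. Our result says that, to the right of $5/6$, the Lindel\"of Hypothesis over $\Q(i)$ leaves no zeros at all. The precise assumption, Hypothesis (L), is stated in Section 2.

\begin{thm}\label{main}
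Assume {\rm(L)}. Then the Dedekind zeta function of $\Q(i)$, and hence $\zeta(s)$, has no zeros with $\Re s>5/6$. As $n\to\infty$,
$$M(n)=O(n^{\theta})\quad\text{for all }\theta>\frac56 .$$
\end{thm}

The theorem is conditional. We have not been able to remove (L), and we claim no improvement of the unconditional exponent. The proof does not use the zero-free half-planes quoted above.

We twist the M\"obius function of $\Z[i]$ by the quartic symbols $(u/\cdot)_4$ and sum over $u$. Every fourth power $u$ reproduces the untwisted sum. Three functional equations turn the total into a similar total in which the fourth powers play no special role. So the untwisted sum is small provided that the other twists are small on average.

This framework comes from earlier work. From \cite{OA1,OA2}, where the symbols are sextic, we take the embedding in a power residue family, the absorption of $\mu$ by Gauss sums, and the use of an auxiliary character sum to favor the untwisted terms. Ji \cite{Ji} placed Kubota's quartic series between two Poisson summations and obtained $\Theta=599/600$ unconditionally. Our bookkeeping of the functional equations was guided by \cite{SW}.

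The difficulty lies with the other twists. De Faveri's quartic large sieve \cite{dF}, for $U$ characters and sums of length $K$, has the factor
$$U+K+U^{3/4}K^{1/2}+U^{1/2}K^{3/4},$$
and this is optimal \cite{dFDH}. It gives square-root cancellation only for $K\le U^{1/2}$. It allows $U^{3/4}$ of the $L$-functions to vanish near $\Re s=3/4$, and we can afford only $U^{5/8}$.

In Section 3 we reach $K=U^{3/4-\eps}$ for coefficients that factor into short pieces. The proof is a recursion by Poisson summation, like those of Heath-Brown \cite{HB} and \cite{OA2}. The new step replaces duality, which would destroy the factorization: on the Gauss sum side we move factors from the inner variable to the outer one. Section 4 deduces a zero density estimate. Sections 5 and 6 contain the proof of Theorem \ref{main}, and Section 7 returns to Bj\"orner's complexes.

\section{Preliminaries}

We collect the notation and the known results that will be used.

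For $a\in\Z[i]$ let $\N a=|a|^2$ and $\al(a)=a/|a|$. Put $\ee(z)=\exp(2\pi i(z+\bar z))$. An element is \emph{primary} if it is congruent to $1$ modulo $(1+i)^3$. The letters $c,m,p$ denote primary elements, and $p$ is prime.

Let $\chi_c(u)=(u/c)_4$. For primary $a,b$, quartic reciprocity reads
$$\chi_a(b)=\langle a,b\rangle\chi_b(a),\qquad \langle a,b\rangle=(-1)^{(\N a-1)(\N b-1)/16}.$$
The sign is bimultiplicative and depends only on $a,b$ modulo $4$.

The Gauss sums $g(\nu,c)=\sum_{d\bmod c}\chi_c(d)\ee(\nu d/c)$ have the following properties; see \cite[\S3]{DDHL} and \cite[Ch.~9]{IR}. If $(r,c)=(c_1,c_2)=1$, then
\begin{equation}\label{g1}
\begin{aligned}
g(r\nu,c)&=\ov{\chi_c(r)}\,g(\nu,c),\\
g(\nu,c_1c_2)&=\chi_{c_1}(c_2)\chi_{c_2}(c_1)\,g(\nu,c_1)g(\nu,c_2).
\end{aligned}
\end{equation}
For squarefree $c$ the first formula holds for all $r$, and $|g(1,c)|^2=\N c$. Furthermore,
\begin{equation}\label{g2}
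g(1,p)^2=-\al(p)\N p .
\end{equation}
If $p^j\,\|\,\nu$, then
\begin{equation}\label{g3}
|g(\nu,p^e)|=\begin{cases}
\varphi(p^e),& e\le j,\ 4\mid e,\\
\N p^{e-1},& e=j+1,\ 4\mid e,\\
\N p^{e-1/2},& e=j+1,\ 4\nmid e,\\
0,&\text{otherwise.}
\end{cases}
\end{equation}

For $u\neq0$ put $\chi^u(m)=\chi_m(u)$. This is a Hecke character whose conductor has norm $O(\N u)$. It is principal if and only if $u$ is a fourth power. A \emph{$2$-character} is a function $\xi(m)=\al(m)^{\ell}\psi(m)$, where $\ell\in\Z$ and $\psi$ is a Dirichlet character modulo a power of $2$. If $\ell\ne0$, then $\xi\chi^u$ is never principal. We write $L(s,\chi)=\sum_m\chi(m)\N m^{-s}$.

\medskip\noindent
{\bf Hypothesis (L).} \emph{For every $2$-character $\xi$ and every $\eps>0$,}
$$L(\tfrac12+it,\xi\chi^u)\ll_{\xi,\eps}\bigl(\N u\,(1+|t|)\bigr)^{\eps}.$$

\begin{lem}\label{standard}
Assume {\rm(L)}. Fix $\xi$ and $C,\de,\eps>0$. Let $\chi=\xi\chi^u$ be nonprincipal, with $\N u\le X^C$. The following hold uniformly as $X\to\infty$.
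\begin{itemize}
\item[(a)] $L(s,\chi)\ll (X(1+|s|))^{\eps}$ for $\Re s\ge1/2$. Hence, for $P\ge1$,
$$\sum_m\chi(m)\exp(-\N m/P)\ll P^{1/2}X^{\eps}.$$
\item[(b)] For $|t|\le X$ there are $o(\log X)$ zeros with $\Re s\ge1/2+\de$ and $|\Im s-t|\le1$.
\item[(c)] Let $\si\ge1/2$. If there is no zero with $\Re s>\si$ and $|\Im s|\le2\log X$, then $1/L(s,\chi)\ll X^{\eps}$ for $\Re s\ge\si+\de$ and $|\Im s|\le\log X$.
\end{itemize}
\end{lem}

These are the usual consequences of the Phragm\'en--Lindel\"of principle, of Jensen's formula, and of the Borel--Carath\'eodory and three circles theorems, respectively. See \cite[\S\S13.1, 13.5, 14.2]{Ti}.

\begin{thm}[Tur\'an; see {\cite[Ch.~5]{Mo}}]\label{turan}
Given complex numbers $z_1,\dots,z_R$ and an integer $k_0\ge0$, there is an integer $k\in(k_0,k_0+R]$ such that
$$\Bigl|\sum_j z_j^k\Bigr|\ge\Bigl(\frac{R}{8e(k_0+R)}\Bigr)^{R}\max_j|z_j|^k .$$
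\end{thm}

For a function $\eta(c)$ of $c$ modulo $4$, Kubota's series is
$$D(s,\nu)=\sum_c\eta(c)\,g(\nu,c)\,\ov{\al(c)}\,\N c^{-s-1/2}\qquad(\Re s>1).$$

\begin{thm}[{\cite[Thm.~2.1]{Di}, \cite[Prop.~4.3]{DDHL}, \cite[\S9.1]{DDFW}}]\label{kubota}
There is a function $G(s)$, holomorphic and without zeros in $\Re s>1/2$, with the following property. If $4\nmid\nu$, then $G(s)D(s,\nu)$ extends to an entire function, which for $\Re s<0$ equals
$$\ov{\al(\nu)}\,\N\nu^{1/2-s}\sum_{j}G_j(1-s)\sum_c\eta_j(\nu,c)\,g(\nu,c)\,\al(c)\,\N c^{s-3/2}.$$
The sum over $j$ is finite. The $G_j$ are holomorphic in $\Re s>1/2$ and independent of $\nu$. The $\eta_j$ depend only on $\nu$ and $c$ modulo a fixed power of $2$. The functions $G$, $G_j$ and $GD$ grow at most exponentially in closed vertical strips within their domains.
\end{thm}

\begin{rem}
The sources use the variable $s+1/2$ and state a vector functional equation indexed by $24$ cusps. The function $G$ is the product of their gamma factor, of $L(4s-1,\bar\al^4)$, and of $2^{4s-2}-1$. The last factor clears the denominators of the scattering matrix. The series at each cusp runs over moduli $i^a(1+i)^bc$. The Chinese Remainder Theorem splits its terms into $g(\nu,c)$ and a $2$-adic factor, and for $4\nmid\nu$ this factor vanishes unless $b$ is bounded. This gives the form above.
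\end{rem}

\section{A mean value theorem for products of prime sums}

Fix $0<\vt<1/2$ and an integer $J\ge1$, and let $X$ be large. Consider disjoint sets of primes $\mathcal P_1,\dots,\mathcal P_J$, where the primes of $\mathcal P_i$ satisfy $P_i<\N p\le2P_i$, and $2\le P_i\le X^{\vt}$.

For $I\subseteq\{1,\dots,J\}$ put $P_I=\prod_{i\in I}P_i$. Let $\mathcal K_I$ be the set of products $\prod_{i\in I}p_i$ with $p_i\in\mathcal P_i$. Let $f$ be multiplicative with $|f(p)|\le1$. Define
$$\Psi_0(u,k)=\chi_k(u),\qquad \Psi_1(u,k)=g(u,k)\,\N k^{-1/2},$$
and, for $j=0,1$,
\begin{align*}
S_j(u;I,f)&=P_I^{-1/2}\sum_{k\in\mathcal K_I}f(k)\Psi_j(u,k),\\
E_j(U,K)&=\sup_{f}\ \max_{P_I\le K}\ \sum_{0<\N u\le U}|S_j(u;I,f)|^2 .
\end{align*}

\begin{thm}\label{mean}
Assume {\rm(L)}. For $0\le\ka<3/4$ there is a constant $B$, depending only on $\ka$, such that for every $C>0$
$$E_0(U,U^{\ka})\ll_{\ka,\vt,J,C}X^{B\vt}\,U\qquad(1\le U\le X^C).$$
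\end{thm}

The limit $3/4$ is best possible, as one sees from the fourth powers $u$ when $f=1$.

In this section all parameters are bounded by fixed powers of $X$. We write $Y\lle Z$ for $Y\ll X^{O(\vt)}Z$, where the constant in the exponent depends at most on $\ka$. By splitting each $\mathcal P_i$ into two classes modulo $4$, at the cost of a constant factor, we can always make the signs $\langle\cdot,\cdot\rangle$ constant.

\begin{lem}\label{poisson}
For $U,K\ge1$ and $j=0,1$,
$$E_j(U,K)\lle U+\sup_{\substack{D,L\ge1\\ DL\le2^JK}}\frac{U}{DL}\,E_{1-j}\Bigl(\frac{X^{\vt}DL^2}{U},\,L\Bigr).$$
\end{lem}

\begin{proof}
Let $k,k'$ be coprime, squarefree and primary. For $V>0$, Poisson summation gives
\begin{multline}\label{poi}
\sum_u\Psi_j(u,k)\ov{\Psi_j(u,k')}\exp\Bigl(-\frac{\N u}V\Bigr)\\
=\frac{\pi V\omega_j(k,k')}{\N(kk')^{1/2}}\sum_h\Psi_{1-j}(h,k)\ov{\Psi_{1-j}(h,k')}\exp\Bigl(-\frac{\pi^2V\N h}{\N(kk')}\Bigr).
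\end{multline}
Here $\omega_0(k,k')=\langle k,k'\rangle\chi_k(-2)\ov{\chi_{k'}(2)}$ and $\omega_1=\ov{\omega_0}$. The case $j=1$ follows from the case $j=0$ by conjugation, since $|\Psi_1(1,k)|=1$.

Majorize $\sum_{0<\N u\le U}|S_j(u;I,f)|^2$ by a sum with weight $\exp(1-\N u/U)$, and expand the square. Write the two variables as $dk$ and $dk'$. Here $d\in\mathcal K_{I_0}$ is their greatest common divisor, $k,k'\in\mathcal K_{I_1}$, and $I=I_0\sqcup I_1$. There are $O(P_{I_0})$ values of $d$, which is offset by the normalization. So it suffices to treat one $d$, with normalizing factor $1/L$, where $L=P_{I_1}$. If $I_1$ is empty, the contribution is $O(U)$.

Suppose that $I_1$ is not empty. By \eqref{g1}, the presence of $d$ changes $f$ by a bounded multiplicative function and imposes the condition $(u,d)=1$. Remove this condition by M\"obius inversion over the $O(1)$ divisors $e$ of $d$, and substitute $eu$ for $u$. This changes $f$ in the same way once more. Put $D=\N e$, so that $DL\le2^JK$, and apply \eqref{poi} with $V=U/D$.

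The term $h=0$ vanishes, and the terms with $\N h>H:=X^{\vt}DL^2/U$ are negligible. In the remaining terms separate the variables by
$$e^{-x}=\frac1{2\pi i}\int_{(1/\log X)}\Gamma(s)x^{-s}\,ds,$$
at the cost of a factor $O(\log X)$. We are left with expressions
$$\frac{U}{DL}\sum_{0<\N h\le H}\frac1L\Bigl|\sum_{\substack{k,k'\in\mathcal K_{I_1}\\(k,k')=1}}f_1(k)\ov{f_2(k')}\,\Psi_{1-j}(h,k)\ov{\Psi_{1-j}(h,k')}\Bigr|,$$
where $f_1,f_2$ are of the same kind as $f$ and do not depend on $h$.

Finally, remove the condition $(k,k')=1$ by inclusion--exclusion over the indices at which $k$ and $k'$ have the same prime. Fix the common factor $d'$. As before, the number of choices is offset by the normalization, and $d'$ only modifies $f_1,f_2$ and contributes the factor $|\Psi_{1-j}(h,d')|^2\le1$. By Cauchy's inequality the sum over $h$ is therefore $O(E_{1-j}(H,L))$.
\end{proof}

The next lemma is the step that takes the place of duality.

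\begin{lem}\label{move}
If $1\le A\le K$, then
$$E_1(U,K)\lle E_1(4^JX^{2\vt}UA^2,\,K/A).$$
\end{lem}

\begin{proof}
Let $P_I\le K$. Remove indices from $I$ one at a time until the remaining set $I_1$ has $P_{I_1}\le K/A$. The removed set $I_0$ has $P_{I_0}\le X^{\vt}A$. For $d\in\mathcal K_{I_0}$ and $k\in\mathcal K_{I_1}$, equation \eqref{g1} and reciprocity give
$$\Psi_1(h,dk)=\langle d,k\rangle\,\Psi_1(h,d)\,\Psi_1(hd^2,k).$$
With the sign made constant, Cauchy's inequality yields
$$|S_1(h;I,f)|^2\ll\sum_{d\in\mathcal K_{I_0}}|S_1(hd^2;I_1,f)|^2 .$$
Now sum over $h$. Each element has $O((\log X)^J)$ representations as $hd^2$.
\end{proof}

\begin{lem}\label{peel}
Assume {\rm(L)}, and suppose that Theorem \ref{mean} holds for $\ka$. Then for all $U,K\ge1$
$$E_0(U,K)\lle U+U^{1-\ka/2}K^{1/2}+U^{1/4}K .$$
\end{lem}

\begin{proof}
Fix $f$. Call $u$ \emph{exceptional} if $|S_0(u;\{i\},f)|>2P_i^{1/4}X^{\vt/J}$ for some $i$. Write $u=u_0v^4$ with $u_0$ fourth-power-free. Replacing $u$ by $u_0$ changes $S_0(u;\{i\},f)$ by $O(\log X)$, so $u_0$ satisfies the same inequality without the factor $2$.

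Let $R$ be the number of such $u_0$ for a given $i$. Distinct $u_0,u_0'$ give a nonprincipal character $\chi^{u_0}\ov{\chi^{u_0'}}$. The Hal\'asz--Montgomery inequality and Lemma \ref{standard}(a) show that
\begin{align*}
R^2P_i^{3/2}X^{2\vt/J}&\ll P_i\sum_{u_0,u_0'}\Bigl|\sum_m\chi_m(u_0)\ov{\chi_m(u_0')}\exp(-\N m/P_i)\Bigr|\\
&\ll RP_i^2+R^2P_i^{3/2}X^{\vt/J}.
\end{align*}
Hence $R\ll P_i^{1/2}$. So there are $\lle U^{1/4}$ exceptional $u$, and each contributes $O(K)$.

For the other $u$, choose a maximal $I'\subseteq I$ with $P_{I'}\le U^{\ka}$. Either $I'=I$ or $P_{I\setminus I'}\le X^{\vt}K/U^{\ka}$. Since $S_0(u;I,f)=\prod_{i\in I}S_0(u;\{i\},f)$, we get
$$|S_0(u;I,f)|^2\lle\bigl(1+(K/U^{\ka})^{1/2}\bigr)\,|S_0(u;I',f)|^2 .$$
Summation over $u$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
The case $\ka=0$ is trivial. Suppose that the theorem holds for some $\ka<3/4$. Inserting Lemma \ref{peel} into Lemma \ref{poisson} with $j=1$ gives
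\begin{equation}\label{E1}
E_1(U,K)\lle U+K+U^{\ka/2}K^{3/2-\ka}+U^{3/4}K^{1/2}.
\end{equation}
Put
$$a=\frac{2}{9-8\ka}<\frac23,\qquad \ka'=\frac1{2-a}.$$
Lemma \ref{move} with $A=L^{1/2-3a/4}$ shows that
$$E_1(X^{O(\vt)}L^a,L)\lle E_1\bigl(X^{O(\vt)}L^{1-a/2},\,L^{1/2+3a/4}\bigr).$$
Apply \eqref{E1} to the right side. The exponents of $L$ in the four terms are
$$1-\frac a2,\qquad \frac12+\frac{3a}4,\qquad \frac34+a\Bigl(\frac98-\ka\Bigr)=1,\qquad 1 .$$
Therefore
\begin{equation}\label{E1b}
E_1(X^{O(\vt)}L^a,L)\lle L .
\end{equation}

Now use Lemma \ref{poisson} with $j=0$ and $K=U^{\ka'}$. From $DL\ll U^{\ka'}$ we get $L\ll(U/D)^{\ka'}$, that is, $DL^2/U\ll L^a$. By \eqref{E1b}, $E_0(U,U^{\ka'})\lle U$. So the theorem holds for $\ka'$. Since
$$\frac1{3/4-\ka'}=\frac1{3/4-\ka}+4,$$
finitely many steps take us past any prescribed exponent below $3/4$.
\end{proof}

\section{A zero density estimate}

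We first show that a zero forces a large prime sum at every small scale.

\begin{lem}\label{detect}
Assume {\rm(L)}. Fix $\xi$, $C$ and $0<\de<a<1/2$, and let $X$ be large. There is a set of $O(\log^3X)$ pairs $(P,f)$, where $X^{a-\de}\le P\le X^{a+\de}$ and $|f(p)|\le1$, with the following property.

Let $\chi=\xi\chi^u$ be nonprincipal with $\N u\le X^C$, and let $\si\ge1/2+\de/a$. If $L(s,\chi)$ has a zero with $\Re s\ge\si$ and $|\Im s|\le2\log X$, then one of the pairs satisfies
$$\Bigl|\sum_{P<\N p\le2P}f(p)\chi(p)\Bigr|\ge P^{\si}X^{-2\de}.$$
\end{lem}

\begin{proof}
Let $t$ be an integer nearest to the ordinate of the zero. Let $A$ be a large constant depending on $a$ and $\de$, and let $k=(a/A+o(1))\log X$ be an integer.

Integrate $-(L'/L)(s+it)\exp(k(s^2+As))$, formed with the primitive character inducing $\chi$, and move the line from $\Re s=2$ to $\Re s=-1/4$. This gives
\begin{equation}\label{explicit}
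\frac1{\sqrt{4\pi k}}\sum_m\frac{\Lambda(m)\chi(m)}{\N m^{it}}\exp\Bigl(-\frac{(\log \N m-Ak)^2}{4k}\Bigr)
=-\sum_\rho z_\rho^k+O(\log^2X),
\end{equation}
where $z_\rho=\exp((\rho-it)^2+A(\rho-it))$. For $\rho=\beta+i\gamma$ we have
$$\log|z_\rho|=A\beta+\beta^2-(\gamma-t)^2 .$$
The zeros with $\beta\le1/2+\de/(3a)$ or $|\gamma-t|\ge A$ contribute at most $X^{a/2+2\de/3+o(1)}$, if $A\ge3a/\de$. By Lemma \ref{standard}(b) there are only $o(\log X)$ other zeros. The given zero is one of them, and it has $|z_\rho|\ge e^{A\si}$.

Apply Theorem \ref{turan} to these zeros, with $k_0=\lfloor(a/A)\log X\rfloor$. Since $a\si\ge a/2+\de$, we find a $k$ for which \eqref{explicit} has modulus at least $X^{a\si-o(1)}$.

For large $A$, the terms with $\N m\notin[X^{a-\de/2},X^{a+\de/2}]$ contribute $O(1)$. The proper prime powers contribute $O(X^{a/2+\de/2})$. Split the remaining sum into dyadic ranges and divide it by $\log X$. One piece has modulus at least $X^{a\si-\de}\ge P^{\si}X^{-2\de}$. Its coefficients are determined by $t$, $k$ and $P$, each of which takes $O(\log X)$ values.
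\end{proof}

\begin{thm}\label{density}
Assume {\rm(L)}. Fix $\xi$ and $C,\eps>0$. Let $0<\N d\le X^C$, $1\le U\le X^C$ and $1/2\le\si\le1$. The number of $u$ with $0<\N u\le U$, such that $\xi\chi^{du}$ is nonprincipal and $L(s,\xi\chi^{du})$ has a zero with $\Re s\ge\si$ and $|\Im s|\le2\log X$, is
$$O\bigl(X^{\eps}\,U^{7/4-3\si/2}\bigr).$$
\end{thm}

\begin{proof}
Choose, in this order, $\ka$ close to $3/4$, a small $\vt$, an integer $J\ge2C/\vt$, distinct numbers $a_1,\dots,a_J\in(\vt/2,\vt)$, and a small $\de$. In particular, the intervals $[a_i-2\de,a_i+2\de]$ are to be disjoint and contained in $(\vt/2,\vt)$. If $\si<1/2+2\de/\vt$, the trivial bound $O(U)$ suffices.

Otherwise apply Lemma \ref{detect} with each $a_i$. At the cost of a factor $O((\log X)^{3J})$ we may assume that the same $J$ pairs $(P_i,f_i)$ serve for all the $u$ being counted. Absorb $\xi(p)\chi_p(d)$ into the coefficients. Since $\prod_iP_i\ge U$, there is an $I$ with $U^{\ka}X^{-\vt}\le P_I\le U^{\ka}$. Each of our $u$ satisfies
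$$|S_0(u;I,f)|^2\ge P_I^{2\si-1}X^{-4J\de}.$$
By Theorem \ref{mean} their number is $\ll X^{(B+1)\vt+4J\de}\,U^{1-\ka(2\si-1)}$, which is of the required size.
\end{proof}

\section{A family of complete exponential sums}

From now on $m$ is squarefree. Define
\begin{align*}
F_{c,m}(h)&=\langle c,m\rangle\,g(h^3,c)\,g(-h,m),\\
T(u;c,m)&=\frac1{\N(cm)}\sum_{h\bmod cm}F_{c,m}(h)\,\ee\Bigl(\frac{uh}{cm}\Bigr).
\end{align*}
Both are at most $\N(cm)$ in modulus. By \eqref{g1},
\begin{equation}\label{homog}
F_{c,m}(rh)=\chi_c(r)\ov{\chi_m(r)}\,F_{c,m}(h)\qquad\text{if }(r,cm)=1 .
\end{equation}

\begin{lem}\label{local}
The function $T(u;c,m)$ is multiplicative in the pair $(c,m)$. Its local values satisfy:
\begin{itemize}
\item[(a)] $T(u;p,1)=-\al(p)\ov{\chi_p(u)}$ and $T(u;1,p)=\chi_p(u)$.
\item[(b)] $|T(u;p,p)|\le \N p$, and $T(u;p,p)=0$ unless $p\mid u$.
\item[(c)] $T(u;p^e,p)=0$ for $e\ge2$, and $T(u;p^e,1)=0$ for $e=2,3$.
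\item[(d)] If $e\ge4$ and $b=\lfloor2e/3\rfloor$, then $|T(u;p^e,1)|\le2\N p^{b}$, and $T(u;p^e,1)=0$ unless $p^b\mid u$.
\end{itemize}
\end{lem}

\begin{proof}
Let $c=c_1c_2$ and $m=m_1m_2$, with $(c_1m_1,c_2m_2)=1$. Write $h=c_2m_2h_1+c_1m_1h_2$. By \eqref{g1}, the product $g(h^3,c)g(-h,m)$ equals $\prod_{j}g(h_j^3,c_j)g(-h_j,m_j)$ times
$$\bigl(\chi_{c_1}(c_2)\chi_{c_2}(c_1)\bigr)^2\,\chi_{c_1}(m_2)\ov{\chi_{m_2}(c_1)}\,\chi_{c_2}(m_1)\ov{\chi_{m_1}(c_2)} .$$
By reciprocity this factor is $\langle c_1,m_2\rangle\langle c_2,m_1\rangle$. Thus $F_{c,m}(h)=F_{c_1,m_1}(h_1)F_{c_2,m_2}(h_2)$, and $T$ is multiplicative.

We have $F_{p,1}(h)=\chi_p(h)g(1,p)$, so the first formula in (a) follows from \eqref{g2}. The second is Fourier inversion. The function $F_{p,p}$ is $\pm g(1,p)^2$ times the indicator of $p\nmid h$. So (b) follows from the evaluation of the Ramanujan sum modulo $p^2$.

Let $e\ge2$. By \eqref{g3}, $g(h^3,p^e)$ vanishes unless $p\mid h$, and then $g(-h,p)=0$. Hence $T(u;p^e,p)=0$. Only two kinds of $h$ contribute to $T(u;p^e,1)$.

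The first kind consists of the multiples of $p^{\lceil e/3\rceil}$. On these $g(h^3,p^e)$ is constant, at most $\N p^e$ in modulus, and zero unless $4\mid e$. They contribute at most $\N p^b$, and nothing unless $p^b\mid u$.

The second kind occurs only if $e=3j+1$, so that $b=2j$. It consists of the $h=p^jh'$ with $p\nmid h'$, for which $g(h^3,p^e)=\chi_p(h')^eg(p^{3j},p^e)$. The sum of $\chi_p(h')^e\ee(uh'/p^{2j+1})$ over $h'$ modulo $p^{2j+1}$ vanishes unless $p^{2j}\mid u$. It is at most $\N p^{2j+1/2}$ if $4\nmid e$, and at most $\N p^{2j+1}$ if $4\mid e$. By \eqref{g3} the contribution is again at most $\N p^b$. This proves (c) and (d).
\end{proof}

The minus sign in (a) is the M\"obius function. For $2$-characters $\xi,\xi'$ and $u\ne0$ put
$$\DD_u(r,q)=\sum_{c,m}T(u;c,m)\,\ov{\al(c)}\,\xi(c)\xi'(m)\,\N c^{-r}\N m^{-q}.$$
Call $d$ \emph{powerful} if it is primary and $p\mid d$ implies $p^2\mid d$. This includes $d=1$.

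\begin{lem}\label{euler}
We have
$$\DD_u(r,q)=\frac{L(q,\xi'\chi^u)}{L(r,\xi\ov{\chi^u})}\,C_u(r,q),$$
where $C_u$ is holomorphic for $\Re r,\Re q>1/2$. If $\si\ge1/2$, $\Re r\ge\si+\de$ and $\Re q\ge1/2+\de$, then
$$C_u(r,q)\ll_{\de} \N u^{\de}\sum_{\substack{d\mid u\\ d\ \mathrm{powerful}}}\N d^{\,1-3\si/2}.$$
\end{lem}

\begin{proof}
Let $x=\xi(p)\ov{\chi_p(u)}\N p^{-r}$ and $x'=\xi'(p)\chi_p(u)\N p^{-q}$. For $p\nmid u$ the Euler factor of $C_u$ is
$$\frac{(1-x+x')(1-x')}{1-x}=1+\frac{x'(x-x')}{1-x},$$
and the product of these converges absolutely. For $p^v\,\|\,u$ with $v\ge1$, Lemma \ref{local} bounds the factor by $O\bigl(1+\sum_{2\le b\le v}\N p^{\,b(1-3\si/2)}\bigr)$.
\end{proof}

\begin{lem}\label{hfe}
Let $Q$ be a power of $2$, let $\omega$ be a function on $\Z[i]$ modulo $Q$, and let $\ell\in\Z$. The series
$$\sum_{h\ne0}\omega(h)F_{c,m}(h)\,\al(h)^{\ell}\,\N h^{-w}$$
extends to an entire function, except for a possible simple pole at $w=1$ when $\ell=0$. It has polynomial growth in vertical strips. For $\Re w<0$ and $z=1-w$ it equals
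$$\gamma_\ell(z)\,\N(2Qcm)^{z}\,\al(cm)^{\ell}\sum_{u\ne0}\omega^*(u,c,m)\,T(u;c,m)\,\al(u)^{-\ell}\,\N u^{-z},$$
where
\begin{align*}
\gamma_\ell(z)&=\pi i^{|\ell|}(2\pi)^{-2z}\,\frac{\Gamma(z+|\ell|/2)}{\Gamma(1-z+|\ell|/2)},\\
\omega^*(u,c,m)&=\frac{\chi_c(-2Q)\ov{\chi_m(-2Q)}}{\N Q}\sum_{x\bmod Q}\omega(cmx)\,\ee\Bigl(-\frac{ux}{2Q}\Bigr).
\end{align*}
\end{lem}

\begin{proof}
This is the functional equation of an Epstein zeta function with coefficients of period $Qcm$. Under the pairing given by $\ee$, the lattice $Qcm\,\Z[i]$ has dual $(2Qcm)^{-1}\Z[i]$, and $\al^{\ell}\N^{-w}$ has Fourier transform $\gamma_\ell(z)\al^{-\ell}\N^{-z}$. The dual coefficients are
$$\frac1{\N(Qcm)}\sum_{h\bmod Qcm}\omega(h)F_{c,m}(h)\,\ee\Bigl(-\frac{uh}{2Qcm}\Bigr).$$
Substitute $h=cmx-2Qy$, with $x$ modulo $Q$ and $y$ modulo $cm$, and use \eqref{homog}.
\end{proof}

The function $\omega^*$ is periodic modulo a power of $2$ in all three variables. If $Q=2$ and $\omega$ is the indicator of $2\nmid h$, then, since $-4=(1+i)^4$,
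\begin{equation}\label{phi}
\omega^*(u,c,m)=\phi(u):=\begin{cases}3/4,&2\mid u,\\-1/4,&2\nmid u.\end{cases}
\end{equation}

\section{The zero-free half-plane}

Hypothesis (L) is in force throughout this section.

Call $\Phi(r,z,q)$ a \emph{test function} if it is holomorphic in the region $\Re z>0$, $\Re(r+z)>1$, and has Gaussian decay in the imaginary parts when the real parts stay in a compact subset of this region. Given $\Phi,\xi,\xi'$, put
$$I_u=\frac1{(2\pi i)^3}\iiint\DD_u(r,q)\,\N u^{-z}\,\Phi(r,z,q)\,X^{3r+2z+q}\,dr\,dz\,dq,$$
taken over $\Re r=\Re q=7/2$ and $\Re z=2$. Call $u\neq0$ \emph{regular} if both $\xi\ov{\chi^u}$ and $\xi'\chi^u$ are nonprincipal.

\begin{prop}\label{regular}
For every $\eps>0$, as $X\to\infty$,
$$\sum_{u\ \mathrm{regular}}|I_u|\ll X^{4+\eps}.$$
\end{prop}

\begin{proof}
Moving $z$ to the right gives $I_u\ll_A X^{14}(X^2/\N u)^A$ for every $A\ge2$. So the terms with $\N u>X^3$ are negligible.

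For $\N u\le X^3$, let $\si_u$ be the maximum of $1/2$ and the real parts of the zeros of $L(r,\xi\ov{\chi^u})$ with $|\Im r|\le2\log X$. Put
$$z_u=\frac74-\frac32\si_u\ge\frac14 .$$
Let $\de>0$ be small. Move $q$ to the line $1/2+\de$ and $z$ to the line $z_u$. Then move the part $|\Im r|\le\log X$ of the $r$-contour to the line $\si_u+\de$. We stay in the domain of $\Phi$, because $\si_u+z_u\ge5/4$. The horizontal segments and the tails are negligible, by Lemma \ref{standard} and the Gaussian decay.

Since $3\si_u+2z_u+1/2=4$, Lemmas \ref{standard} and \ref{euler} give
$$I_u\ll X^{4+O(\de)}\,\N u^{-z_u}\sum_{\substack{d\mid u\\ d\ \mathrm{powerful}}}\N d^{\,1-3\si_u/2}
=X^{4+O(\de)}\sum_{\substack{u=du'\\ d\ \mathrm{powerful}}}\N d^{-3/4}\,(\N u')^{-z_u}.$$

Fix $d$. Sort the $u'$ into dyadic ranges of the norm, and the values $\si_{du'}$ into intervals of length $\de$. By Theorem \ref{density}, applied to the conjugate characters, each class contributes $\ll X^{O(\de)}$ to $\sum_{u'}(\N u')^{-z_u}$. The sum of $\N d^{-3/4}$ over powerful $d$ converges.
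\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define
$$\mathcal Z(s,w,y)=\sum_{2\nmid h}\ \sum_{c,m}\frac{F_{c,m}(h)\,\ov{\al(c)}}{\N c^{s+1/2}\,\N h^{w}\,\N m^{y+1/2}}$$
and
$$I(X)=\frac1{(2\pi i)^3}\iiint\mathcal Z(s,w,y)\,G(s)\,(w-1)\,e^{s^2+w^2+y^2}X^{3s+2w+y}\,ds\,dw\,dy,$$
taken over $\Re s=\Re y=5$ and $\Re w=16$. We evaluate $I(X)$ in two ways. When a functional equation is applied, the contour is moved term by term, and the series converge absolutely on the first and last lines.

\medskip
\emph{Step 1: Poisson summation.} For each $c,m$ move $w$ to the line $-1$ and apply Lemma \ref{hfe} with $\ell=0$. The factor $w-1$ removes the pole. Introduce the variables
\begin{equation}\label{change}
r=s+w-\tfrac12,\qquad z=1-w,\qquad q=y+w-\tfrac12 ,
\end{equation}
for which $3s+2w+y=3r+2z+q$. By \eqref{phi} we get
\begin{equation}\label{first}
I(X)=\sum_{u\ne0}\phi(u)\,I_u .
\end{equation}
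Here $\xi=\xi'=1$, and the test function is
$$\Phi(r,z,q)=-z\,\gamma_0(z)\,16^z\,G(r+z-\tfrac12)\,e^{s^2+w^2+y^2}.$$

\medskip
\emph{Step 2: Kubota's functional equation.} Start again from the definition of $I(X)$. For fixed $h,m$ the sum over $c$ is $g(-h,m)D(s,h^3)$, with $\eta(c)=\langle c,m\rangle$. Note that $4\nmid h^3$. Move $s$ to the line $-4$ and apply Theorem \ref{kubota}. Put
$$s'=1-s,\qquad w'=w+3s-\tfrac32 .$$
Then $3s+2w=3s'+2w'$, and the new lines are $\Re s'=5$ and $\Re w'=5/2$. The product $G\mathcal Z$ is replaced by a finite sum of terms
$$G_j(s')\sum_{h,c,m}\frac{\eta'_j(h,c,m)\,F_{c,m}(h)\,\al(c)\,\al(h)^{-3}}{\N c^{s'+1/2}\,\N h^{w'}\,\N m^{y+1/2}},$$
where $\eta_j'$ is periodic modulo a fixed power of $2$.

Move $w'$ to the line $-1$ and apply Lemma \ref{hfe} with $\ell=-3$. Make the substitution \eqref{change}, with $s',w'$ in place of $s,w$. Expand the periodic factors into Dirichlet characters $\psi(c)\psi'(m)$. This expresses $I(X)$ as a finite sum of series $\sum_{u\ne0}b_uI_u$, with bounded $b_u$, with new test functions, and with
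$$\xi=\al^{-1}\psi,\qquad \xi'=\al^{-3}\psi' .$$
For these characters \emph{every} $u$ is regular. Proposition \ref{regular} gives
\begin{equation}\label{second}
I(X)\ll X^{4+\eps}.
\end{equation}

\medskip
\emph{Step 3: The fourth powers.} We return to the data of Step 1. The $u$ that are not regular are the fourth powers $v^4$, one for each nonzero ideal $(v)$. By \eqref{first}, \eqref{second} and Proposition \ref{regular},
\begin{equation}\label{powers}
\sum_{(v)}\phi(v^4)\,I_{v^4}\ll X^{4+\eps}.
\end{equation}

Let $\zeta_2(s)=(1-2^{-s})\zeta_{\Q(i)}(s)$. By \eqref{homog}, the Euler factor of $\DD_{v^4}$ at $p$ depends only on the exponent $j$ of $p$ in $v$. Put
$$x=\N p^{-r},\qquad x'=\N p^{-q},\qquad t=\N p^{-4z}.$$
By Lemma \ref{local} that factor is $1-x+x'$ for $j=0$. For $j\ge1$ it is $1+R_j$, where
$$|R_j|\le R:=\N p\,|xx'|+2\sum_{e\ge4}\N p^{\,e(2/3-\Re r)} .$$
Consequently
$$\sum_{(v)}\frac{\phi(v^4)\,\DD_{v^4}(r,q)}{\N v^{4z}}=\frac{\zeta_2(q)\,\zeta_2(4z)}{\zeta_2(r)}\,H(r,z,q),$$
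where
$$H=\Bigl(-\frac14+\frac{3/4}{2^{4z}-1}\Bigr)\prod_p\frac{1-x'}{1-x}\Bigl[1+(1-t)\Bigl(x'-x+\sum_{j\ge1}t^jR_j\Bigr)\Bigr].$$
The factor at $p$ is $1+O\bigl(|xx'|+|x'|^2+|t|(|x|+|x'|+R)\bigr)$. So the product converges absolutely, and uniformly in the imaginary parts, in each of the following ranges:
\begin{enumerate}
\item[(i)] $\Re r>1$, $\Re z>1/4$, $\Re q>1/2$;
\item[(ii)] $\Re r>1$, $\Re z>0$, $q=1$;
\item[(iii)] $\Re r>5/6$, $z=1/4$, $q=1$.
\end{enumerate}

In range (iii), $H$ does not vanish. Indeed, the first factor equals $1/2$. Since $\N p\ge5$, we have $t=x'\le1/5$, $|x|<0.27$ and $R<3.2$. So the square bracket differs from $1+(1-t)t$ by at most $|x|+tR<1$.

In \eqref{powers}, take the sum inside the integral and move to $\Re r=1+\de$, $\Re z=1/4+\de$. Move $q$ to the line $1/2+\de$, passing the pole at $q=1$. The new integral is $O(X^{4+6\de})$, by (i). In the residue move $z$ to the line $\de$, passing the pole at $z=1/4$. The new integral is $O(X^{4+5\de})$, by (ii). The double residue is a nonzero constant times $X^{3/2}W(X)$, where
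$$W(X)=\frac1{2\pi i}\int_{(2)}\frac{H(r,\tfrac14,1)\,\Phi(r,\tfrac14,1)}{\zeta_2(r)}\,X^{3r}\,dr .$$
It follows that $W(X)\ll X^{5/2+\eps}$ for $X\ge1$.

\medskip
\emph{Step 4: Conclusion.} Moving $r$ to the right shows that $W(X)\ll_AX^A$ for $X\le1$. Hence the Mellin transform $3\int_0^\infty W(X)X^{-3r-1}dX$ is holomorphic for $\Re r>5/6$. By Mellin inversion and analytic continuation it equals
$$\frac{H(r,\tfrac14,1)\,\Phi(r,\tfrac14,1)}{\zeta_2(r)} .$$
The function $\Phi(r,\frac14,1)$ is a nonzero constant times $G(r-\frac14)\exp((r-\frac14)^2)$. So the numerator has no zeros in $\Re r>5/6$, and therefore neither has $\zeta_2(r)$.

Finally, $\zeta_{\Q(i)}(s)=\zeta(s)L(s,\chi_{-4})$, and the second factor is entire. So $\zeta(s)\neq0$ for $\Re s>5/6$, and the bound for $M(n)$ follows.
\end{proof}

\section{Some consequences for the number-theoretic complexes}

Besides $\De_n$, Bj\"orner constructs a CW complex $\tDn$ with one cell for each positive integer up to $n$. Its reduced Euler characteristic is minus the summatory Liouville function. For both complexes he shows that the Betti numbers are asymptotically divided equally between even and odd degrees \cite[\S\S3, 5]{Bj}. Theorem \ref{main} supplies an error term.

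\begin{cor}
Assume {\rm(L)}, and let $\theta>5/6$. As $n\to\infty$, the Euler characteristics of $\De_n$ and $\tDn$ are $O(n^{\theta})$, and
$$\sum_{k\ \mathrm{even}}\beta_k(\De_n)=\frac n{\pi^2}+O(n^{\theta}),\qquad
\sum_{k\ \mathrm{even}}\beta_k(\tDn)=\frac n6+O(n^{\theta}).$$
The same formulas hold for the sums over odd $k$.
\end{cor}

\begin{proof}
The reduced Euler characteristics are $-M(n)$ and $-\sum_{r\le\sqrt n}M(\lfloor n/r^2\rfloor)$. Both are $O(n^\theta)$ by Theorem \ref{main}. The computations in \cite{Bj}, carried out with Gegenbauer's error term $O(\sqrt n)$ for the number of squarefree integers, give
$$\sum_k\beta_k(\De_n)=\frac{2n}{\pi^2}+O(\sqrt n),\qquad
\sum_k\beta_k(\tDn)=\frac n3+O(\sqrt n\log n).$$
Now add and subtract the alternating sums.
\end{proof}

\begin{rem}
For the first of these two sums, \cite{Bj} quotes the sharper error exponent $17/54$. That exponent is due to Jia and was proved under the Riemann Hypothesis, so we have not used it.
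\end{rem}

\end{document}
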